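# Optimal Strong Approximation of Empirical Processes via Kernel Smoothing

Claude

*Autonomous unpublished manuscript*

**Abstract.** Strong approximations couple an empirical process with a Gaussian process, and underlie many methods for uniform inference. The best attainable error is known only for special function classes and distributions. We show that, up to logarithmic factors, it equals the error made by the best kernel smoother of bounded variance. The upper bound holds for every distribution and every bounded class, with no entropy, smoothness or covariance condition. The matching lower bound holds whenever polynomially many cells of the sample space resolve the class. This covers every VC class of sets under every distribution, and every class when the data are recorded to logarithmically many digits. As applications, we identify the optimal rate $n^{-1/8}$ for planar convex sets and obtain nearly root-$n$ couplings for multivariate distribution functions of independent or dyadic data. We also find the smoothness threshold for root-$n$ coupling of the Hájek projection of a dyadic kernel density estimator.

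## 1 Introduction

Let $X_1,X_2,\ldots$ be independent with law $P$, and let $\mathcal F$ be a class of bounded functions with mean zero. Write $S_n(f)=\sum_{i\le n}f(X_i)$, and let $G$ be the centered Gaussian process with the covariance of $S_1$. We study the optimal coupling error

$$
\Delta_n=\inf\,\mathbb E\sup_{f\in\mathcal F}\big|S_n(f)-\sqrt n\,G(f)\big|,
$$

where the infimum is over joint laws of the sample and $G$. The strong approximation rate for the normalized process is $\Delta_n/\sqrt n$. Bounds on it justify confidence bands even when $\mathcal F$ changes with $n$ and there is no weak limit.

Two methods supply most upper bounds. The construction of Komlós, Major and Tusnády (1975), or KMT, gives $\Delta_n\lesssim\log n$ for intervals on the line. Its extensions use geometric conditions on $\mathcal F$ and $P$ (Tusnády, 1977; Massart, 1989; Rio, 1994; Koltchinskii, 1994; Cattaneo and Yu, 2025). Couplings of finite-dimensional projections apply more widely, but usually lose a power of $n$ (Yurinskii, 1978; Dudley and Philipp, 1983; Berthet and Mason, 2006; Cattaneo, Masini and Underwood, 2026). For Euclidean and Hilbert norms, sharp moment bounds were recently obtained by Fang et al. (2026) and Ruan (2026).

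Lower bounds have been proved one class at a time, for example by Beck (1985) for balls and by Huang et al. (2026) for smoothness classes. The analysis of dyadic kernel density estimators by Cattaneo, Feng and Underwood (2024) illustrates the resulting difficulty. One term there is handled by KMT under a bounded variation assumption, and another by Yurinskii's coupling at a rate whose optimality is left open. We know of no earlier result that determines the attainable rate for a general pair $(P,\mathcal F)$.

This paper gives such a result. Section 2 defines a *smoothing error* $s_k$, which measures how little the empirical process of $k$ observations, and its Gaussian counterpart, can be changed by a kernel smoother of bounded variance. It is the value of a convex optimization problem that involves no coupling.

Section 3 contains our two main results. Firstly, for every $P$ and $\mathcal F$,

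$$
\Delta_n\lesssim(\log en)^{7/2}\Big(1+\max_{k\le n}s_k\Big).
$$

Secondly, under a finite resolution condition, every good coupling yields a good smoother. Hence $\max_{m\le n}\Delta_m$ and $\max_{k\le n}s_k$ agree up to logarithms (Theorem 3.3). This equivalence holds for each distribution separately.

Section 4 treats convex sets and multivariate distribution functions, and Section 5 treats dyadic data. Section 6 concludes. All proofs are in the appendix.

### 1.1 Notation

Throughout, $L=\log(en)$. For $z$ indexed by $\mathcal F$, set $\|z\|=\sup_{f\in\mathcal F}|z(f)|$. Hilbert norms are written $|\cdot|$. We write $a\lesssim b$ if $a\le Cb$, with $C$ universal unless stated otherwise. For random elements of $\mathbb R^{\mathcal F}$, $\mathrm W_1(U,V)$ is the infimum of $\mathbb E\|U-V\|$ over couplings. A bounded class is of *VC type* if its $L^2$ covering numbers are at most $(C/\varepsilon)^v$ under every probability measure.

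## 2 Setup

**Assumption 2.1 (Data and function class).** The $X_i$ are i.i.d. with law $P$ on a standard Borel space $\mathcal X$. The class $\mathcal F$ is countable, and each $f\in\mathcal F$ is measurable with $Pf=0$ and $\sup_x|f(x)|\le1$.

Both $P$ and $\mathcal F$ may depend on $n$. In examples we center functions, and rescale them by constants, without comment.

Let $H=\{g\in L^2(P):Pg=0\}$. We take $G$ to be isonormal on $H$, so that $\mathbb E[G(g)G(g')]=\langle g,g'\rangle$. By the gluing lemma, any coupling of the two processes on $\mathcal F$ extends to the sample and the whole of $G$. Thus $\Delta_n=\mathrm W_1(S_n,\sqrt nG)$. For an operator $T$ on $H$, we write $S_nT$ and $GT$ for the processes $f\mapsto S_n(Tf)$ and $f\mapsto G(Tf)$.

### 2.1 Smoothers

**Definition 2.1 (Smoothing error).** A *smoother of size $k$* is an operator $Tg(x)=\langle t(x),g\rangle$ on $H$, whose measurable kernel $t:\mathcal X\to H$ satisfies

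$$
\int t\,dP=0,\qquad \sup_x|t(x)|^2\le k,\qquad |Tg|\le|g|\ \text{ for all }g\in H.
$$

The *smoothing error* is

$$
s_k=\inf_T\Big\{\mathbb E\|S_k(I-T)\|+\sqrt k\,\mathbb E\|G(I-T^*)\|\Big\},
$$

where the infimum is over smoothers of size $k$.

To interpret this, put $\widehat p=k^{-1}\sum_{i\le k}t(X_i)$. This is a centered kernel density estimator, with integrated variance at most one, and $S_k(Tf)=k\int f\widehat p\,dP$. The first term of $s_k$ therefore compares the empirical process with its smoothed version. The second does the same for $G$, using the transposed kernel.

Examples include histograms with $k$ equiprobable cells and convolution kernels on the $d$-dimensional torus with bandwidth of order $k^{-1/d}$. Smoothers of a given size form a convex set, and they satisfy

$$
T^*g=\int g(x)t(x)\,dP(x),\qquad \operatorname{tr}(T^*T)=\int|t|^2\,dP\le k. \tag{1}
$$

### 2.2 Finite resolution

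For a finite measurable partition of $\mathcal X$, let $Q$ be conditional expectation given the cell. Let $\delta_{n,N}$ be the infimum of $\mathbb E\|S_n(I-Q)\|$ over partitions with at most $N$ cells. The next condition is needed only for lower bounds.

**Assumption 2.2 (Finite resolution).** For a constant $A\ge1$, we have $\delta_{n,N}\le AL$ for some $N\le(en)^A$.

**Lemma 2.1 (Sufficient conditions).** Assumption 2.2 holds in each of the following cases.

1. $P$ is supported on at most $(en)^A$ points and $\mathcal F$ is arbitrary.
2. $\mathcal F$ is uniformly Hölder on a bounded subset of $\mathbb R^d$ and $P$ is arbitrary.
3. $\mathcal F$ consists of the indicators of a VC class of sets and $P$ is arbitrary.

In the last two cases, $A$ depends on neither $n$ nor $P$.

## 3 Main results

### 3.1 Strong approximation

**Theorem 3.1 (Smoothers give couplings).** Under Assumption 2.1, for every $n\ge1$,

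$$
\Delta_n\lesssim L^{7/2}\Big(1+\max_{k\le n}s_k\Big).
$$

The constant does not depend on the size of $\mathcal F$. The theorem therefore applies to sums of bounded i.i.d. vectors in any separable Banach space. Smoothers for different $k$ need not be nested, commuting or self-adjoint.

The proof doubles the Gaussian part of the sum at each stage. After smoothing, one observation is a small Cameron–Martin shift of the Gaussian part already present. We expand the effect of that shift along a path through smoothers of sizes $1,2,4,\ldots$. The key estimate, Lemma A.2, bounds the contribution at size $k$ by an empirical process of only $k$ observations, in an arbitrary norm.

Several ingredients have precedents. Dedecker, Merlevède and Rio (2014) combine Lindeberg's method with Kantorovich duality. Zhai (2018) absorbs summands into an accumulated Gaussian. Ambrosio, Stra and Trevisan (2019) smooth and then linearize in the matching problem.

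### 3.2 Optimality

**Theorem 3.2 (Couplings give smoothers).** Under Assumption 2.1, let $n,N\ge1$ and $\Lambda=\log(enN)$. For every integer $k\ge2n\Lambda$,

$$
s_k\lesssim\frac kn\,\Lambda^2\,\big(1+\Delta_n+\delta_{n,N}\big).
$$

The smoother is explicit: its kernel is the conditional mean of $\sqrt nG$ given the cell of one observation. To bound its error we adapt Pisier's (1980) estimate for the Rademacher projection.

Now put $\Delta_n^*=1+\max_{m\le n}\Delta_m$ and $s_n^*=1+\max_{k\le n}s_k$.

**Theorem 3.3 (The optimal strong approximation rate).** Under Assumptions 2.1 and 2.2,

$$
(AL)^{-4}\,s_n^*\ \lesssim\ \Delta_n^*\ \lesssim\ L^{7/2}\,s_n^*.
$$

Some condition like Assumption 2.2 is necessary. Let $X_i$ be uniform on the unit sphere of $\mathbb R^p$ with $p=4n$, and let $\mathcal F$ be a countable dense set of unit linear functionals. For $m\le n$, the vectors $S_m$ and $\sqrt mG$ are rotation invariant. Their squared lengths have mean $m$ and variance at most $2m^2/p$. Giving them the same direction shows that $\Delta_m\le2$. On the other hand, if $e_1,\ldots,e_p$ are the normalized coordinate functions, then (1) gives $p^{-1}\sum_a|e_a-T^*e_a|^2\ge1/4$ for every smoother of size $n$. Hence $s_n\gtrsim\sqrt n$.

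## 4 Application: set-indexed processes

Theorem 3.2 can be applied to a finite subclass, so it is useful even when Assumption 2.2 fails for the full class.

**Corollary 4.1 (Convex sets).** Let $P$ be uniform on $[0,1]^2$, and let $\mathcal F$ consist of the indicators of convex polygons in the square with algebraic vertices. Then

$$
n^{3/8}L^{-3}\lesssim1+\Delta_n\lesssim n^{3/8}L^{7/2}.
$$

The restriction on vertices only makes the class countable. The upper exponent is that of Massart (1989), and the lower bound appears to be new. Thus $n^{-1/8}$ is the optimal normalized rate, up to logarithms. The discrepancy of convex sets has the smaller order $n^{1/3}$, again up to logarithms (Schmidt, 1975; Beck, 1988), so it does not determine the coupling error.

The next lemma uses ridge regression as the smoother.

**Lemma 4.1 (Hilbertian classes).** Under Assumption 2.1, suppose that $f(x)=\langle a_f,b(x)\rangle$ in a separable Hilbert space, with $b$ measurable and $\sup_x|b(x)|\le\beta$. Let $\omega=\mathbb E\sup_f|G'(a_f)|$, where $G'$ is isonormal on that space. Then $s_k\lesssim\beta\omega\sqrt{\log(ek)}$, and hence $\Delta_n\lesssim L^4(1+\beta\omega)$.

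**Corollary 4.2 (Distribution functions).** Let $x\mapsto\mu_x$ be a probability kernel from $\mathcal X$ to $\mathbb R^d$, and let $\mathcal F=\{x\mapsto\mu_x((-\infty,v]):v\in\mathbb Q^d\}$. For every $P$, we have $\Delta_n\lesssim L^{d+9/2}$, with a constant depending only on $d$.

Point masses $\mu_x$ give the multivariate empirical distribution function. For $d\ge3$, the published bounds known to us lose a power of $n$. See Dedecker, Merlevède and Rio (2014) and the survey in Cattaneo, Masini and Underwood (2026).

## 5 Application: dyadic data

Let $W_{ij}=W(A_i,A_j,V_{ij})\in\mathbb R^d$ for $1\le i<j\le n$. Here $W$ is measurable and symmetric in its first two arguments, and $(A_i)$ and $(V_{ij})$ are independent i.i.d. families in standard Borel spaces. We take $P$ to be the law of $A_1$. Define

$$
D_n(g)=\frac1{n-1}\sum_{i<j}\big(g(W_{ij})-\mathbb Eg(W_{12})\big),\qquad
\bar g(a)=\mathbb E[g(W_{12})\mid A_1=a]-\mathbb Eg(W_{12}).
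$$

**Corollary 5.1 (Dyadic empirical processes).** Let $\mathcal G$ be a countable VC-type class with values in $[0,1]$, and let $\mathcal F=\{\bar g:g\in\mathcal G\}$. The infimum over couplings of $\mathbb E\sup_g|D_n(g)-\sqrt nG(\bar g)|$ differs from $\Delta_n$ by at most a constant depending on the VC characteristics.

In particular, let $F$ be the distribution function of $W_{12}$, and let $\widehat F$ be the empirical distribution function of the $W_{ij}$. There is a centered Gaussian process $Z_n$ with

$$
\mathbb E\sup_{v\in\mathbb Q^d}\big|\sqrt n\,(\widehat F(v)-F(v))-Z_n(v)\big|\lesssim\frac{L^{d+9/2}}{\sqrt n},
$$

where the constant depends only on $d$.

Now take $d=1$, and let $K$ be a Lipschitz kernel supported on $[-1,1]$ with integral one. The Hájek projection of the dyadic kernel density estimator is $2S_n(g_w)/n$, where $g_w$ is the centered version of

$$
a\mapsto\int\frac1hK\Big(\frac{s-w}h\Big)f_{W\mid A}(s\mid a)\,ds.
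$$

**Corollary 5.2 (Smoothness threshold).** Let $\mathcal F=\{g_w:w\in[0,1]\cap\mathbb Q\}$ and $\gamma\in(0,1]$. Suppose that $f_{W\mid A}(\cdot\mid a)$ is bounded and $\gamma$-Hölder, uniformly in $a$. For $n^{-2}\le h\le1/4$,

$$
\Delta_n\lesssim L^6\,h^{-(1/2-\gamma)_+}.
$$

Conversely, if $\gamma<1/2$ and $n^{-1}\le h\le1/4$, some such dyadic law has $1+\Delta_n\gtrsim L^{-3}h^{\gamma-1/2}$. Constants depend only on $K$ and the bounds on $f_{W\mid A}$.

Cattaneo, Feng and Underwood (2024) obtain $\Delta_n\lesssim L$ with Lipschitz conditional densities, scalar latent variables and bounded variation in $a$. At the cost of logarithms, the last two conditions can be dropped and the first weakened to $\gamma=1/2$, but no further.

## 6 Conclusion

Under finite resolution, the optimal Gaussian coupling error of an empirical process equals an optimal smoothing error up to logarithms. Our logarithmic powers are not sharp; for intervals we do not recover the single logarithm of KMT. The couplings are for a fixed sample size and are controlled in expectation. Sequential versions, exponential tail bounds and non-identically distributed observations are left for future work. The last would be needed to treat the edge-level term of a degenerate dyadic process by this method.

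## Appendix: Proofs

### A.1 Preliminary lemmas

We use the following standard facts. For (F1)–(F3), see Ledoux and Talagrand (1991). Below, $\varepsilon_i$ are independent signs and $g_i$ are independent standard normal variables.

**(F1)** For any operator $T$ on $H$, $\mathbb E\|S_kT\|$ is nondecreasing and subadditive in $k$. Hence $\mathbb E\|S_mT\|\le\lceil m/k\rceil\,\mathbb E\|S_kT\|$.

**(F2)** For centered Gaussian vectors with $\operatorname{Cov}Z\preceq\operatorname{Cov}Z'$, we have $\mathbb E\|Z\|\le\mathbb E\|Z'\|$ in any seminorm.

**(F3)** For independent centered vectors $w_i$, we have $\mathbb E\|\sum\varepsilon_iw_i\|\le2\mathbb E\|\sum w_i\|\lesssim\mathbb E\|\sum g_iw_i\|$. For fixed vectors, $\mathbb E\|\sum g_iw_i\|\le\mathbb E\max_i|g_i|\cdot\mathbb E\|\sum\varepsilon_iw_i\|$.

**(F4)** (Maurey–Pisier; Pisier, 1986, Theorem 2.2.) Let $Z,Z'$ be i.i.d. centered Gaussian vectors, and let $\Psi$ be a $C^1$ map into a finite-dimensional normed space with $\Psi(Z)$ integrable. Then $\mathbb E\|\Psi(Z)-\mathbb E\Psi(Z)\|\le\frac\pi2\mathbb E\|D\Psi(Z)Z'\|$.

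**(F5)** For a countable, bounded, centered VC-type class with variances $O(1/n)$, both $\mathbb E\|S_n\|$ and $\sqrt n\,\mathbb E\|G\|$ are $O(L)$. This follows from Chernozhukov, Chetverikov and Kato (2014, Corollary 5.1) and Dudley's entropy bound.

**Lemma A.1 (Gram matrices).** Let $y_1,\ldots,y_k$ be i.i.d. in a separable Hilbert space, with $|y_i|\le1$ and $k\,\mathbb E[y_1\otimes y_1]\preceq I$. Their Gram matrix $\Gamma$ satisfies $\mathbb E\exp\|\Gamma\|_{\rm op}\le6k$.

**Proof.** By projection and monotone convergence, we may assume the dimension is finite. Put $M_i=y_i\otimes y_i$. Since $0\preceq M_i\preceq I$, we have $\log\mathbb Ee^{M_i}\preceq(e-1)\mathbb EM_i$. Tropp (2012, Lemma 3.4) states that $\mathbb E\operatorname{tr}\exp\sum M_i\le\operatorname{tr}\exp\sum\log\mathbb Ee^{M_i}$. Also $\|\Gamma\|_{\rm op}=\|\sum M_i\|_{\rm op}$, and $e^{(e-1)x}-1\le5x$ on $[0,1]$. Therefore

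$$
\mathbb Ee^{\|\Gamma\|_{\rm op}}-1\le\operatorname{tr}\big(e^{(e-1)k\mathbb EM_1}-I\big)\le5k\operatorname{tr}\mathbb EM_1\le5k.\qquad\square
$$

**Lemma A.2 (Domination by a small sample).** Let $\mathcal F$ be finite and let $k\le n$ be a positive integer. Let $t$ be the kernel of a smoother of size $k$, and let $\zeta(x)=G(t(x))/\sqrt k$, in a jointly measurable version. Suppose that $w:\mathcal X\to\mathbb R^{\mathcal F}$ has mean zero and $\|w(x)\|\le3\sqrt n$. Let $\chi(x,z)$ be measurable and $C^1$ in $z$, with

$$
\mathbb E\chi(x,\zeta(x))=0,\qquad|\partial_z\chi(x,z)|\le(1+|z|)e^{|z|/\sqrt L}
$$

for all $x$ and $z$. Then

$$
\mathbb E\Big\|k\int w(x)\chi(x,\zeta(x))\,dP(x)\Big\|\lesssim L^{3/2}\Big(1+\mathbb E\Big\|\sum_{i\le k}w(X_i)\Big\|\Big).
$$

**Proof.** Take $X_1,\ldots,X_k$ independent of $G$, and put $Z_i=\zeta(X_i)$. By Jensen's inequality, the left side is at most $\mathbb E\|\sum_iw(X_i)\chi(X_i,Z_i)\|$.

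Condition on the sample. This sum then has mean zero, and $Z$ is Gaussian with covariance $\Gamma$, the Gram matrix of the vectors $t(X_i)/\sqrt k$. By (F4), the conditional expectation of its norm is at most

$$
\frac\pi2\,\mathbb E\Big\|\sum_ia_iZ_i'\,w(X_i)\Big\|,\qquad a_i=\partial_z\chi(X_i,Z_i).
$$

Given $Z$, the covariance of $(a_iZ'_i)_i$ is at most $\max_ia_i^2\,\|\Gamma\|_{\rm op}I$. By (F2) and (F3), the last display is at most a constant times

$$
\mathbb E\max_i|a_i|\cdot\|\Gamma\|_{\rm op}^{1/2}\sqrt L\,R,\qquad R=\mathbb E_\varepsilon\Big\|\sum_i\varepsilon_iw(X_i)\Big\|.
$$

Let $Z_*=\max_i|Z_i|$. Each $Z_i$ has variance at most one, so $\mathbb EZ_*^2\lesssim L$ and

$$
\mathbb Ee^{2Z_*/\sqrt L}\le\big(\mathbb Ee^{2\sqrt LZ_*}\big)^{1/L}\le(2ke^{2L})^{1/L}\lesssim1.
$$

By Cauchy–Schwarz, $\mathbb E\max_i|a_i|\lesssim\sqrt L$, uniformly in the sample.

It remains to bound $L\,\mathbb E[\|\Gamma\|_{\rm op}^{1/2}R]$. By (F3), the event $\|\Gamma\|_{\rm op}\le3L$ contributes at most a constant times $L^{3/2}\mathbb E\|\sum w(X_i)\|$. Since $T^*T\preceq I$, Lemma A.1 shows that the complement has probability at most $6n^{-2}$. We always have $\|\Gamma\|_{\rm op}^{1/2}R\le3n^2$, so the complement contributes $O(L)$. $\square$

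**Lemma A.3 (Doubling the Gaussian part).** Let $\mathcal F$ be finite and $B=s_n^*$. Then $\mathbb E\|G\|\le B$. Moreover, let $0<\lambda\le n$, and let $M_\lambda$ be Poisson with mean $\lambda$. With $M_\lambda$, the sample and $G$ independent,

$$
\mathrm W_1\big(S_{M_\lambda}+\sqrt\lambda\,G,\ \sqrt{2\lambda}\,G\big)\lesssim L^{5/2}B.
$$

**Proof.** For a smoother of size one, (1) gives $\mathbb E\|GT^*\|\le\int\mathbb E|G(t(x))|\,dP\le1$. Hence $\mathbb E\|G\|\le s_1+1\le B$. If $\lambda<L$, the distance is at most $\mathbb E\|S_{M_\lambda}\|+\sqrt\lambda\,\mathbb E\|G\|\le L+\sqrt LB$. We may therefore assume $\lambda\ge L$.

*Part 1: smoothing the observations.* Choose $J\ge0$ with $2^J\le\lambda/L<2^{J+1}$. For $0\le j\le J$, choose a smoother $T_j$ of size $2^j$, with kernel $t_j$, whose objective value in Definition 2.1 is at most $B$. Put $T_{-1}=0$, $t_{-1}=0$, $T=T_J$ and $t=t_J$. By (F1),

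$$
\mathbb E\|S_{M_\lambda}(I-T)\|\le(\lambda2^{-J}+1)B\le3LB.
$$

So we may replace $S_{M_\lambda}$ by $S_{M_\lambda}T$.

*Part 2: interpolation.* For $\theta\in[0,1]$, put $m=(1+\theta)\lambda$ and

$$
Y_\theta=S_{M_{(1-\theta)\lambda}}T+\sqrt m\,G.
$$

Let $\varphi:\mathbb R^{\mathcal F}\to\mathbb R$ be $1$-Lipschitz for $\|\cdot\|$, with bounded derivatives of every positive order. By Kantorovich–Rubinstein duality and mollification, it suffices to show that $|\frac d{d\theta}\mathbb E\varphi(Y_\theta)|\lesssim L^{5/2}B$.

For $h\in H$, write $\iota h=(\langle h,f\rangle)_{f\in\mathcal F}$ and $u(h)=\mathbb E\varphi(Y_\theta+\iota h)$. The Poisson part of $Y_\theta$ has jumps $\iota t(X_i)$, so

$$
\frac d{d\theta}\mathbb E\varphi(Y_\theta)=\frac\lambda{2\sqrt m}\mathbb E[D\varphi(Y_\theta)G]-\lambda\int\big(u(t(x))-u(0)\big)\,dP(x).
$$

Let $\mathcal E(h)=\exp\{G(h)/\sqrt m-|h|^2/(2m)\}$. The Cameron–Martin formula gives

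$$
Du(h)v=\mathbb E\big[D\varphi(Y_\theta)\iota v\cdot\mathcal E(h)\big],\qquad
D^2u(0)(h,v)=\frac1{\sqrt m}\mathbb E\big[D\varphi(Y_\theta)\iota v\cdot G(h)\big].
$$

Define the remainder $\rho(h)=u(h)-u(0)-Du(0)h-\frac12D^2u(0)(h,h)$. Since $D^2u(0)$ is symmetric,

$$
D\rho(h)v=\mathbb E\Big[D\varphi(Y_\theta)\iota v\cdot\big(\mathcal E(h)-1-G(h)/\sqrt m\big)\Big]. \tag{2}
$$

We have $\int t\,dP=0$, and (1) gives $\int\iota t(x)\,G(t(x))\,dP(x)=GT^*T$. Therefore

$$
\frac d{d\theta}\mathbb E\varphi(Y_\theta)=\frac\lambda{2\sqrt m}\mathbb E\big[D\varphi(Y_\theta)\,G(I-T^*T)\big]-\lambda\int\rho(t(x))\,dP(x). \tag{3}
$$

*Part 3: the covariance term.* Let $k=2^J$ and write $I-T^*T=(I-T^*)+T^*(I-T)$. With $\zeta(x)=G(t(x))/\sqrt k$, (1) gives

$$
\sqrt k\,G\big(T^*(I-T)f\big)=k\int(f-Tf)(x)\,\zeta(x)\,dP(x).
$$

Apply Lemma A.2 with $\chi(x,z)=z$ and $w(x)=((f-Tf)(x))_f$, whose norm is at most $1+\sqrt k$. Together with the choice of $T$, this yields $\sqrt k\,\mathbb E\|G(I-T^*T)\|\lesssim L^{3/2}B$. Since $\lambda/\sqrt m\le\sqrt{2Lk}$, the first term of (3) is $O(L^2B)$.

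*Part 4: the remainder.* Put $h_{j,a}=(1-a)t_{j-1}+at_j$ for $a\in[0,1]$. As $\rho(0)=0$,

$$
\rho(t(x))=\sum_{j=0}^J\int_0^1D\rho(h_{j,a}(x))\big(t_j(x)-t_{j-1}(x)\big)\,da. \tag{4}
$$

Fix $j$ and $a$, and now let $k=2^j$. By convexity, $h=h_{j,a}$ is the kernel of a smoother of size $k$. Set

$$
w=\iota(t_j-t_{j-1}),\qquad\zeta(x)=\frac{G(h(x))}{\sqrt k},\qquad v_x=\frac{|h(x)|^2}k\le1,\qquad\beta=\sqrt{\frac km}\le\frac1{\sqrt L},
$$

and

$$
\chi(x,z)=\frac\lambda k\Big(e^{\beta z-\beta^2v_x/2}-1-\beta z\Big).
$$

Then $\mathbb E\chi(x,\zeta(x))=0$. Using $|e^y-1|\le|y|e^{y_+}$ and $\lambda\beta^2/k\le1$, we get $|\partial_z\chi|\le(1+|z|)e^{|z|/\sqrt L}$. Also $\|w(x)\|\le2\sqrt k$, and (F1) gives

$$
\mathbb E\Big\|\sum_{i\le k}w(X_i)\Big\|\le\mathbb E\|S_k(I-T_j)\|+\mathbb E\|S_k(I-T_{j-1})\|\le3B.
$$

For $j=0$ this uses $\|S_1\|\le1$. By (2), Fubini's theorem and Lemma A.2,

$$
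\Big|\lambda\int D\rho(h(x))\big(t_j(x)-t_{j-1}(x)\big)\,dP(x)\Big|\le\mathbb E\Big\|k\int w(x)\chi(x,\zeta(x))\,dP(x)\Big\|\lesssim L^{3/2}B.
$$

There are $O(L)$ terms in (4), so the second term of (3) is $O(L^{5/2}B)$. $\square$

For the last lemma, let $J_0,J_1,\ldots$ be the projections of either the Hoeffding decomposition for independent variables or the Wiener chaos decomposition for $G$.

**Lemma A.4 (First-order projections).** Suppose that $Z(f)=Z_1(f)+\langle Y,f\rangle$, where $J_1Z_1(f)=Z_1(f)$ and $Y$ is $H$-valued with $\mathbb E|Y|^2\le R^2$. Then

$$
\mathbb E\|J_1Z\|\lesssim\log^2(2+R)\,\big(1+\mathbb E\|Z\|\big).
$$

**Proof.** For $r\in[0,1]$, the operator $P_r=\sum_jr^jJ_j$ is Markov and preserves the underlying law. In the Hoeffding case it resamples each variable with probability $1-r$. In the Gaussian case it is the Ornstein–Uhlenbeck operator. Thus $\mathbb E\|P_rZ\|\le\mathbb E\|Z\|$.

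Markov's polynomial inequality gives $|p'(0)|\le4q^2\sup_{[0,1/2]}|p|$ for polynomials $p$ of degree at most $q$. By the Hahn–Banach theorem, there is a signed measure $\nu$ on $[0,1/2]$, of total variation at most $4q^2$, with $\int p\,d\nu=p'(0)$ for all such $p$. Its moments $c_j=\int r^j\,d\nu$ satisfy $c_1=1$, vanish for all other $j\le q$, and satisfy $|c_j|\le4q^22^{-q}$ for $j>q$. Hence

$$
J_1Z(f)=\int P_rZ(f)\,d\nu(r)-\Big\langle\sum_{j>q}c_jJ_jY,\ f\Big\rangle.
$$

Since $|f|\le1$, orthogonality gives $\mathbb E\|J_1Z\|\le4q^2(\mathbb E\|Z\|+2^{-q}R)$. Take $q=\lceil\log_2(2+R)\rceil$. $\square$

### A.2 Main results

**Proof (Theorem 3.1).** Put $B=s_n^*$, which we may assume finite.

*Part 1: finite classes.* Let $\Delta_0=0$. Fix $1\le r\le n$ and put $\lambda=r/2$. Let $M$ be Poisson with mean $\lambda$, and put $r'=(r-M)_+$.

Given $M$, draw $M$ observations with sum $S_M$. Independently of them, draw an optimal coupling $(S'_{r'},G)$ for $r'$ further observations. The conditional law of $G$ given $(M,S_M)$ is fixed, so $G$ is independent of $(M,S_M)$. Given $M$, the $\max(M,r)$ observations are i.i.d. The sum of the first $r$ of them differs from $S_M+S'_{r'}$ by at most $(M-r)_+$ in norm. Therefore

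$$
\mathrm W_1\big(S_r,\ S_M+\sqrt\lambda G\big)\le\mathbb E(M-r)_++\mathbb E\Delta_{r'}+\mathbb E\big|\sqrt{r'}-\sqrt\lambda\big|\,\mathbb E\|G\|.
$$

We have $(M-r)_+\le(M-\lambda)^2/(4\lambda)$, so the first term is at most $1/4$. Also $|\sqrt{r'}-\sqrt\lambda|\le|M-\lambda|/\sqrt\lambda$, which has mean at most one. Lemma A.3 now gives

$$
\Delta_r\le\mathbb E\Delta_{r'}+CL^{5/2}B,\qquad\text{while}\qquad\mathbb Er'\le\frac r2+\frac14\le\frac{3r}4.
$$

Iterate the step $r\mapsto r'$ from $r_0=n$, stopping at zero. The resulting chain has $\mathbb P(r_i\ge1)\le\min\{1,(3/4)^in\}$, so its expected number of steps is $O(L)$. Hence $\Delta_n\lesssim L^{7/2}B$.

*Part 2: countable classes.* Take finite classes increasing to $\mathcal F$. Their smoothing errors are at most those of $\mathcal F$. Extend the couplings from Part 1 to $\mathbb R^{\mathcal F}\times\mathbb R^{\mathcal F}$ by gluing. They have fixed marginals, so a subsequence converges weakly in the product topology. By lower semicontinuity, the limit satisfies the bound on each finite subclass. Monotone convergence gives the bound on $\mathcal F$. $\square$

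**Proof (Theorem 3.2).** We may assume $\Delta_n<\infty$.

*Part 1: the partition.* Choose a partition attaining $\delta_{n,N}$ to within one. Merge all cells of probability below $1/(nN)$ into a largest cell $C$. The union $U$ of these small cells has $P(U)\le1/n$. The function $Qf$ changes by at most $2$ on $U$, and by at most $2P(U)/P(C)$ on $C$. Thus $\mathbb E\|S_n(I-Q)\|$ increases by at most $4$. From now on, every cell has probability at least $1/(nN)$ and $\mathbb E\|S_n(I-Q)\|\le\delta_{n,N}+5$.

Choose a coupling attaining $\Delta_n$ to within one. After a uniformly random permutation of the observations, the law of $(X_i,G)$ does not depend on $i$. Let $\xi_i$ be the cell containing $X_i$, and put

$$
D=S_nQ-\sqrt nG,\qquad\text{so that}\qquad\mathbb E\|D\|\le\eta:=\Delta_n+\delta_{n,N}+6.
$$

*Part 2: the smoother.* For an event $E$ of positive probability, Jensen's inequality applied to $e^{aG(g)}$, optimized over $a$, gives

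$$
\big|\mathbb E[G(g)\mid E]\big|\le|g|\sqrt{2\log(1/\mathbb P(E))}. \tag{5}
$$

We may therefore define $t(x)\in H$ by

$$
Tg(x)=\langle t(x),g\rangle=\sqrt n\,\mathbb E[G(g)\mid\xi_1\text{ is the cell of }x].
$$

Then $\int t\,dP=0$ and $|t(x)|^2\le2n\Lambda\le k$. For $g,g'\in H$,

$$
\mathbb E[S_n(Qg')G(g)]=\sqrt n\,\langle g',Tg\rangle. \tag{6}
$$

By Cauchy–Schwarz, the left side is at most $\sqrt n\,|g'||g|$. So $T$ is a smoother of size $k$.

*Part 3: the empirical term.* Let $Z=\mathbb E[D\mid\xi_1,\ldots,\xi_n]$. Its first Hoeffding projection is

$$
J_1Z(f)=S_n(Qf)-\sqrt n\sum_i\mathbb E[G(f)\mid\xi_i]=S_n(Qf-Tf).
$$

Every value of $(\xi_1,\ldots,\xi_n)$ has probability at least $(nN)^{-n}$. By (5), $Z$ has the form required in Lemma A.4, with $Z_1=S_nQ$ and $|Y|^2\le2n^2\Lambda$. Hence $\mathbb E\|S_n(Q-T)\|\lesssim\Lambda^2\eta$, and so $\mathbb E\|S_n(I-T)\|\lesssim\Lambda^2\eta$.

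*Part 4: the Gaussian term.* Now let $Z=\mathbb E[D\mid G]$. By (6), its first chaos projection is $\sqrt nG(T^*-I)$. We have $S_n(Qf)=\langle y,f\rangle$ with

$$
y=\sum_i\big(\mathbf 1_{\xi_i}/P(\xi_i)-1\big),\qquad|y|\le n\sqrt{nN}.
$$

Lemma A.4, with $Z_1=-\sqrt nG$ and $Y=\mathbb E[y\mid G]$, gives $\sqrt n\,\mathbb E\|G(I-T^*)\|\lesssim\Lambda^2\eta$.

By (F1), replacing $n$ by $k$ in these two bounds costs a factor of at most $2k/n$. $\square$

**Proof (Theorem 3.3).** The upper bound is Theorem 3.1. For the lower bound, take $N$ from Assumption 2.2, so that $\Lambda=\log(enN)\le2AL$. Fix $k\le n$.

If $k\ge2\Lambda$, apply Theorem 3.2 with sample size $m=\lfloor k/(2\Lambda)\rfloor$. We have $k/m\le4\Lambda$, and $\delta_{m,N}\le\delta_{n,N}$ by (F1). Therefore $s_k\lesssim\Lambda^3(\Delta_n^*+AL)\lesssim(AL)^4\Delta^*_n$.

If $k<2\Lambda$, take $T=0$. Since $\mathbb E\|G\|\le1+\Delta_1$, we get $s_k\le k+\sqrt k\,\Delta_n^*$. $\square$

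**Proof (Lemma 2.1).** In the first case use singletons. In the second, with Hölder exponent $\alpha\le1$, cubes of side $n^{-1/\alpha}$ give $|f-Qf|\lesssim1/n$ pointwise.

In the third, choose an $L^1(P)$ net of radius $1/n$ in the class of sets. Its size is polynomial in $n$. The dual of a VC class is VC (Assouad, 1983), so by Sauer's lemma the net generates a partition with polynomially many cells. Let $f^\circ$ be the net element approximating $f$. Then $(I-Q)f=(I-Q)(f-f^\circ)$. Since $S_n(Qg)$ is the conditional mean of $S_n(g)$ given the cells of the observations, (F5) gives

$$
\mathbb E\|S_n(I-Q)\|\le2\,\mathbb E\sup_f|S_n(f-f^\circ)|\lesssim L.\qquad\square
$$

### A.3 Applications

**Proof (Corollary 4.1).**

*Part 1: upper bound.* Let $T=T^*$ be conditional expectation on $\lfloor\sqrt k\rfloor^2$ equal squares. The boundary of a convex set meets $O(\sqrt k)$ squares, so $|f-Tf|<\sigma$ for some $\sigma\asymp k^{-1/4}$.

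The $L^2$ bracketing entropy of planar convex sets is $O(1/\varepsilon)$ (van der Vaart and Wellner, 1996, Corollary 2.7.9). The same holds for $\{f-Tf\}$, because conditional expectation is a positive contraction. The entropy integral up to $\sigma$ is thus $\mathcal J\lesssim k^{-1/8}$. Lemma 3.4.2 of the same book gives

$$
\mathbb E\|S_k(I-T)\|\lesssim\sqrt k\,\mathcal J\Big(1+\frac{\mathcal J}{\sigma^2\sqrt k}\Big)\lesssim k^{3/8}.
$$

Dudley's bound gives the same order for the Gaussian term. Now apply Theorem 3.1.

*Part 2: a finite subclass.* Let $k=\lceil C_1nL\rceil$ and $M=\lceil C_0(k\log(ek))^{1/4}\rceil$, with large constants $C_0,C_1$ chosen below. Inscribe a regular $2M$-gon in the circle of radius $1/4$ about the origin, with a vertex at $(1/4,0)$. Joining consecutive even-numbered vertices cuts off triangles $U_1,\ldots,U_M$. Each has base of order $M^{-1}$, height of order $M^{-2}$ and area $\alpha\asymp M^{-3}$.

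Let $\mathcal F_0$ consist of the convex polygons obtained by deleting any set of these triangles and translating by any $z\in M^{-3}\mathbb Z^2\cap[1/4,3/4]^2$. Their edges lie on $O(M^7)$ lines. Hence $\delta_{n,N}=0$ for $\mathcal F_0$, with $N\lesssim M^{14}$.

Put $u_{a,z}=\mathbf 1_{U_a+z}-\alpha$. For fixed $z$, the range of a linear functional $Z$ over these polygons has length $\sum_a|Z(u_{a,z})|$. Let $u=u_{a,z}$ with $(a,z)$ uniformly distributed. Every smoother $T$ of size $k$ then satisfies

$$
\sqrt k\,\mathbb E\sup_{f\in\mathcal F_0}|G(f-T^*f)|\gtrsim\sqrt k\,M\,\mathbb E|u-T^*u|. \tag{7}
$$

*Part 3: no smoother preserves the triangles.* Let $u'=u_{a',z'}$ be an independent copy of $u$. Let $O$ be the area of $(U_a+z)\cap(U_{a'}+z')$, so that $\langle u,u'\rangle=O-\alpha^2$.

The grid mesh is of smaller order than the height of a triangle. A fixed point therefore lies in $U_{a'}+z'$ with probability $O(\alpha)$, and so $\mathbb E[O\mid a,a']\lesssim\alpha^2$. The angle between the two base lines is $\pi j/M$ for an integer $0\le j\le M/2$. For fixed $a$, each $j$ arises from at most four values of $a'$. Intersecting two strips of width $O(M^{-2})$ gives $O\lesssim\alpha/(1+j)$. Consequently

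$$
\mathbb E\langle u,u'\rangle^2\lesssim\alpha^3\,\frac{\log M}M.
$$

Since $T$ is a contraction, (1) gives $\|TT^*\|_{\rm HS}^2\le k$. By Cauchy–Schwarz for the Hilbert–Schmidt inner product,

$$
\mathbb E|T^*u|^2=\operatorname{tr}\big(TT^*\,\mathbb E[u\otimes u]\big)\le\sqrt{k\,\mathbb E\langle u,u'\rangle^2}\lesssim\alpha\sqrt{\frac{k\log M}{M^4}}.
$$

For large $C_0$ this is at most $\alpha(1-\alpha)/4=|u|^2/4$, so $\mathbb E|u-T^*u|\gtrsim\sqrt\alpha$. By (7), the smoothing error of $\mathcal F_0$ satisfies $s_k\gtrsim\sqrt{k/M}\gtrsim n^{3/8}$.

Finally choose $C_1$ so that $k\ge2n\log(enN)$. Theorem 3.2 gives the lower bound for $\mathcal F_0$, and hence for $\mathcal F$. $\square$

**Proof (Lemma 4.1).** Centering $b$ at most doubles $\beta$, and by rescaling we may then take $\beta=1$. Define $Ua=\langle a,b(\cdot)\rangle\in H$, $\Sigma=U^*U$ and $\tau=1/k$. The operator $T=U(\Sigma+\tau)^{-1}U^*$ is a self-adjoint contraction. Its kernel $t(x)=U(\Sigma+\tau)^{-1}b(x)$ has $|t(x)|^2\le k/4$, because $\Sigma(\Sigma+\tau)^{-2}\preceq I/(4\tau)$.

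The residual is $(f-Tf)(x)=\langle a_f,y(x)\rangle$, where $y=\tau(\Sigma+\tau)^{-1}b$. Here $|y|\le1$ and $k\,\mathbb E[y\otimes y]\preceq I$. By (F2), the Gaussian term in $s_k$ is at most $\omega$. By (F3), (F2) and Lemma A.1,

$$
\mathbb E\|S_k(I-T)\|\lesssim\mathbb E\sup_f\Big|\Big\langle a_f,\sum_{i\le k}g_iy(X_i)\Big\rangle\Big|\le\omega\,\mathbb E\|\Gamma\|_{\rm op}^{1/2}\lesssim\omega\sqrt{\log(ek)}.\qquad\square
$$

**Proof (Corollary 4.2).** Apply the randomized probability integral transform to each coordinate. We may then assume that $\int\mu_x\,dP(x)$ has uniform marginals on $[0,1]$, and that $v$ ranges over a countable subset of $[0,1]^d$.

Choose $r$ with $n\le2^r<2n$, and round each coordinate of $v$ down to a multiple of $2^{-r}$. The resulting differences take values in $[0,1]$ and have means at most $d/n$. By Jensen's inequality, integrating a VC-type class against a probability kernel preserves its covering bound. So (F5) shows that rounding changes $\Delta_n$ by $O(L)$.

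Let $b(x)=(\mu_x(R))_R$, where $R$ runs over dyadic boxes with all sides at least $2^{-r}$. Each point lies in at most $(r+1)^d$ such boxes, so $|b(x)|^2\le(r+1)^d$. Each grid orthant is a disjoint union of at most $(r+1)^d$ boxes, and we let $a_f$ be the indicator vector of that collection. There are $O(n^d)$ grid orthants, so $\omega\lesssim L^{(d+1)/2}$. Lemma 4.1 gives the result. $\square$

**Proof (Corollary 5.1).** The Hoeffding-type decomposition used by Cattaneo, Feng and Underwood (2024) reads

$$
D_n(g)=\sum_i\bar g(A_i)+\frac1{n-1}\sum_{i<j}q_g(A_i,A_j)+\frac1{n-1}\sum_{i<j}\big(g(W_{ij})-\mathbb E[g(W_{ij})\mid A_i,A_j]\big).
$$

The $q_g$ are bounded degenerate kernels, and form a VC-type class by Jensen's inequality. Hence $\mathbb E\sup_g|\sum_{i<j}q_g(A_i,A_j)|\lesssim n$ (Nolan and Pollard, 1987, Theorem 6). Given $(A_i)$, the last sum has independent centered terms. Symmetrization and Dudley's bound show that its expected supremum is also $O(n)$.

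Thus $\mathbb E\sup_g|D_n(g)-S_n(\bar g)|\lesssim1$, and the first claim follows by gluing. For the second, apply Corollary 4.2 with $\mu_a$ the law of $W_{12}$ given $A_1=a$, and use $\sqrt n(\widehat F-F)=2D_n/\sqrt n$. $\square$

**Proof (Corollary 5.2).**

*Part 1: upper bound.* Uniformly in $a$, the function $w\mapsto g_w(a)$ is bounded and

$$
|g_w(a)-g_{w'}(a)|\lesssim\min\big\{|w-w'|^\gamma,\ h^{\gamma-1}|w-w'|\big\}.
$$

The first bound follows by a change of variables. The second matters only for $|w-w'|\le h$, where we subtract $f_{W\mid A}(w\mid a)$ inside the integral and use the Lipschitz property of $K$.

Expand $w\mapsto g_w(a)$ in the Faber–Schauder basis of tent functions of height one. Put $\kappa=h^{-(1/2-\gamma)_+}$ and $\pi_j=\min\{1,(2^jh)^{-1/4}\}$. The $2^j$ coefficients at level $j$ have Euclidean norm $O(\kappa\pi_j^2)$.

Form $b(a)$ from the coefficients, dividing level $j$ by $\pi_j$. Form $a_f$ from the basis values at $w$, multiplying level $j$ by $\pi_j$. Tents at one level have disjoint interiors, and $\log(1/h)\lesssim L$. Hence

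$$
\beta^2\lesssim\kappa^2\sum_j\pi_j^2\lesssim\kappa^2L,\qquad\omega\lesssim\sum_j\pi_j\sqrt{j+1}\lesssim L^{3/2}.
$$

Lemma 4.1 gives $\Delta_n\lesssim\kappa L^6$.

*Part 2: lower bound.* Let $M$ be a power of two in $(1/(8h),1/(4h)]$, and let $(H_{ab})$ be an $M\times M$ Hadamard matrix. Put $w_b=(2b-1)/(2M)$, $N=2M+1$, $k=\lceil2n\log(enN)\rceil$ and $\epsilon=M/(4k)$.

Let $A_1$ equal $0$ with probability $1-\epsilon$, and otherwise be uniform on $\{1,\ldots,M\}\times\{-1,1\}$. Fix a Lipschitz function $\psi$ supported on $[-2,2]$, with integral zero and $|\psi|\le1/10$, that equals a constant $c>0$ on $[-1,1]$. Define $p_0=0$ and

$$
p_{(a,\sigma)}(s)=\sigma h^\gamma\sum_bH_{ab}\,\psi\Big(\frac{s-w_b}h\Big).
$$

Give $W_{ij}$ the conditional density $\phi+p_{A_i}+p_{A_j}$, where $\phi$ is the standard normal density. Then $f_{W\mid A}(\cdot\mid x)=\phi+p_x$, which is bounded and $\gamma$-Hölder with universal constants.

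For this law, $g_{w_b}=ch^\gamma\sqrt\epsilon\,e_b$, where the $e_b$ are orthonormal in $H$ and vanish at $0$. By (1) and Bessel's inequality, every smoother of size $k$ satisfies

$$
\sum_b|T^*e_b|^2\le\int_{x\ne0}|t(x)|^2\,dP(x)\le k\epsilon=\frac M4.
$$

Some $b$ therefore has $|e_b-T^*e_b|\ge1/2$. It follows that $s_k\gtrsim h^\gamma\sqrt{k\epsilon}\asymp h^{\gamma-1/2}$. Since $\delta_{n,N}=0$, Theorem 3.2 completes the proof. $\square$

## References

Ambrosio, L., Stra, F. and Trevisan, D. (2019). A PDE approach to a 2-dimensional matching problem. *Probab. Theory Related Fields* 173.

Assouad, P. (1983). Densité et dimension. *Ann. Inst. Fourier* 33.

Beck, J. (1985). Lower bounds on the approximation of the multivariate empirical process. *Z. Wahrsch. Verw. Gebiete* 70.

Beck, J. (1988). On the discrepancy of convex plane sets. *Monatsh. Math.* 105.

Berthet, P. and Mason, D. M. (2006). Revisiting two strong approximation results of Dudley and Philipp. arXiv:math/0612701.

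Cattaneo, M. D., Feng, Y. and Underwood, W. G. (2024). Uniform inference for kernel density estimators with dyadic data. *J. Amer. Statist. Assoc.* 119. arXiv:2201.05967.

Cattaneo, M. D., Masini, R. P. and Underwood, W. G. (2026). Higher-order Yurinskii coupling. arXiv:2611.41795.

Cattaneo, M. D. and Yu, R. R. (2025). Strong approximations for empirical processes indexed by Lipschitz functions. *Ann. Statist.* 53. arXiv:2406.04191.

Chernozhukov, V., Chetverikov, D. and Kato, K. (2014). Gaussian approximation of suprema of empirical processes. *Ann. Statist.* 42.

Dedecker, J., Merlevède, F. and Rio, E. (2014). Strong approximation of the empirical distribution function for absolutely regular sequences in $\mathbb R^d$. *Electron. J. Probab.* 19.

Dudley, R. M. and Philipp, W. (1983). Invariance principles for sums of Banach space valued random elements and empirical processes. *Z. Wahrsch. Verw. Gebiete* 62.

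Fang, X., Su, Z.-Y., Wang, J. and Wang, X. (2026). Sharp fourth-moment Wasserstein CLT bounds. arXiv:2610.35354.

Huang, L., Lin, J., Wang, T. and Pang, L. (2026). The positivity barrier in empirical-to-Gaussian approximation. arXiv:2612.19842.

Koltchinskii, V. I. (1994). Komlós–Major–Tusnády approximation for the general empirical process and Haar expansions of classes of functions. *J. Theoret. Probab.* 7.

Komlós, J., Major, P. and Tusnády, G. (1975). An approximation of partial sums of independent RV's, and the sample DF. I. *Z. Wahrsch. Verw. Gebiete* 32.

Ledoux, M. and Talagrand, M. (1991). *Probability in Banach Spaces*. Springer.

Massart, P. (1989). Strong approximation for multivariate empirical and related processes, via KMT constructions. *Ann. Probab.* 17.

Nolan, D. and Pollard, D. (1987). U-processes: rates of convergence. *Ann. Statist.* 15.

Pisier, G. (1980). Un théorème sur les opérateurs linéaires entre espaces de Banach qui se factorisent par un espace de Hilbert. *Ann. Sci. École Norm. Sup.* 13.

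Pisier, G. (1986). Probabilistic methods in the geometry of Banach spaces. *Lecture Notes in Math.* 1206. Springer.

Rio, E. (1994). Local invariance principles and their application to density estimation. *Probab. Theory Related Fields* 98.

Ruan, Y. (2026). Simultaneous coordinate-wise Wasserstein central limit theorem in high dimensions. arXiv:2611.33258.

Schmidt, W. M. (1975). Irregularities of distribution IX. *Acta Arith.* 27.

Tropp, J. A. (2012). User-friendly tail bounds for sums of random matrices. *Found. Comput. Math.* 12.

Tusnády, G. (1977). A remark on the approximation of the sample DF in the multidimensional case. *Period. Math. Hungar.* 8.

van der Vaart, A. W. and Wellner, J. A. (1996). *Weak Convergence and Empirical Processes*. Springer.

Yurinskii, V. V. (1978). On the error of the Gaussian approximation for convolutions. *Theory Probab. Appl.* 22.

Zhai, A. (2018). A high-dimensional CLT in $\mathcal W_2$ distance with near optimal convergence rate. *Probab. Theory Related Fields* 170.
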